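# Volume as viewed from a Heegaard surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Hempel's theorem and geometrization, a closed orientable 3-manifold with a Heegaard splitting of distance at least three is hyperbolic. We show that such a splitting also determines the volume, up to a factor of order $\log g$, where $g$ is the genus. The volume is compared with the number of edge insertions and deletions needed to pass from meridians of one handlebody to meridians of the other. The constants are universal, both bounds are attained, and the hypothesis on the distance cannot be weakened.

## 0. Introduction

Throughout, $(S;V,W)$ is a Heegaard splitting of genus $g\ge2$ of a closed orientable 3-manifold $M$. A *meridian* of a handlebody is an essential curve in its boundary which bounds a disk in it. Hempel [He] defined $d(S)$ as the least distance in the curve complex from a meridian of $V$ to a meridian of $W$. He proved that $d(S)\le2$ if $M$ is Seifert fibered or contains an essential torus. With Haken's lemma and geometrization, this says that $d(S)\ge3$ forces $M$ to be hyperbolic, and so to have positive volume. Our aim is to read the size of that volume from the splitting.

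The *regions* of a graph $G\subset S$ are the components of $S-G$. Call $G$ *admissible* if each region has cyclic, possibly trivial, image in $\pi_1(V)$ or in $\pi_1(W)$. A *move* adds or deletes one edge. An added edge is an arc meeting $G$ at most in its endpoints, or a circle meeting $G$ at most once. Isotopies are free.

A *system* for a handlebody is a union of disjoint meridians whose disks cut it into balls and solid tori. The *edge distance* $e(S)$ is the least number of moves leading, through admissible graphs, from a system for $V$ to a system for $W$.

**Main Theorem.** *There is a universal constant $C$ such that every splitting with $d(S)\ge3$ satisfies*
$$C^{-1}\,e(S)\ \le\ \operatorname{vol}(M)\ \le\ C\,e(S)\log g .$$

The edge distance refines Hempel's distance. In section 1 we show:

**Theorem.** $(g-1)(d(S)-2)\le 2e(S)$.

In particular $(g-1)(d(S)-2)\le 2C\operatorname{vol}(M)$ for every splitting of a hyperbolic manifold. Section 7 shows that the Main Theorem can be improved only in the value of $C$:

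**Theorem.** *In every genus there is a splitting of distance at least three with $\operatorname{vol}(M)=O(e(S))$. For infinitely many $g$ there is one with $e(S)\log g=O(\operatorname{vol}(M))$. The lower bound fails for splittings of distance two.*

Hartshorn [Ha] and Scharlemann and Tomova [ST] extended Hempel's theorem by bounding $d(S)$ in terms of the genus of other surfaces. For large distance, Hamenstädt and Jäckel [HJ] bound the volume below by a multiple of $d(S)$. Two-sided estimates by pants distance are due to Brock [Br] for mapping tori, and to Brock and Souto for splittings (see [So]). The constants in these volume estimates depend on the genus. Kobayashi and Rieck [KR2], sharpening Schleimer [Sc], proved $g=O(\operatorname{vol}M)$ when $d(S)\ge3$ and $M$ satisfies a genericity condition.

Section 2 proves the upper bound and sections 3–6 the lower bound. Section 3 adapts the almost normal surface arguments of Rubinstein, Thompson [Tm] and Stocking [St]. The idea of carrying a graph across a triangulation, crossing a whole parallelity bundle in one step, is due to Lackenby and Purcell [LP]. They used it to estimate triangulation complexity in fixed genus. What removes the genus here is the canonical graph of section 4.

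We do not answer:

**Question.** *Is there another natural distance on $S$ which is comparable to the volume with no logarithmic loss?*

## 1. Preliminaries

Constants implied by $O(\cdot)$ are universal. Edges are counted after suppressing vertices of valence two. To *prune* a graph is to remove its hanging trees and tree components. A graph containing an admissible graph is admissible.

Let $Y\subset S$ be a connected subsurface, or a connected graph identified with its regular neighborhood. Put $r(Y)=0$ if $Y$ lies in a disk. Otherwise add to $Y$ its complementary disks, and let $r(Y)$ be minus the Euler characteristic of the result. Call $Y$ *cyclic* if $r(Y)=0$. For disconnected $Y$, sum over the components.

**1.1 Lemma.** *Cutting along a circle does not change $r$. Cutting along an arc, or deleting an edge, lowers $r$ by at most one.*

*Proof.* An inessential circle cuts off a part lying in a disk. An essential circle cuts the filled surface into parts none of which is a disk, and Euler characteristic is additive. For the second statement, $Y$ is divided by circles into the cut surface and a union of annuli and one band. The latter has $r\le1$. ∎

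Thus $r$ is monotone, and $r(G)+r(S-G)=2g-2$.

**1.2 Theorem.** $(g-1)(d(S)-2)\le2e(S)$.

*Proof.* Assume $d(S)\ge3$. An admissible graph contains an essential curve, so it cannot miss meridians of both $V$ and $W$. If it misses no meridian, its regions are cyclic by the loop theorem, and it has $r=2g-2$.

In a shortest sequence of moves, let $G_i$ be the last graph missing a meridian $m$ of $V$. Let $G_j$ be the first later graph missing a meridian $m'$ of $W$. Then $G_i\subset G_{i+1}$, $G_j\subset G_{j-1}$ and $j\ge i+2$.

Call a graph a *frame* if it has $r=2g-2$ and misses some essential curve. For $i<k<j$, any subgraph of $G_k$ missing an essential curve extends to a frame in $G_k$. To see this, add edges until $r$ first equals $2g-2$. Before the last edge is added some region is non-cyclic, and one arc cannot cut it into parts lying in disks.

So there are frames in these $G_k$, each containing all but at most one edge of its predecessor. Count also the edges $G_{i+1}-G_i$ and $G_{j-1}-G_j$ as deletions. There are then at most $e(S)$ deletions.

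Divide them into $n\le\lceil e(S)/(2g-3)\rceil$ consecutive groups of at most $2g-3$. By 1.1, the part of a frame surviving a group has $r\ge1$, so it contains an essential curve. Consecutive curves lie in a common frame and are at distance at most two. The first misses $m$ and the last misses $m'$. Hence $d(S)\le2n\le2+2e(S)/(g-1)$. ∎

## 2. The upper bound

The proof combines Gromov's and Thurston's coning argument [Th] with the random search trees of [SA].

**2.1 Theorem.** *If $M$ is hyperbolic then $\operatorname{vol}(M)=O(e(S)\log g)$.*

*Proof.* *Small graphs.* Take a shortest sequence of moves. In the dual graph of each term, identify all regions which contain essential curves, and choose a spanning tree. Delete the edges dual to this tree, and prune. The result is admissible, and it has $O(g)$ edges apart from circle components.

A move changes the dual graph at $O(1)$ edges and vertices. So the trees can be chosen to change by $O(1)$ edges at each move. Passing through unions of consecutive terms, we get a sequence of $O(e(S))$ moves, with the same ends, in which every component has $O(g)$ edges.

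Give each circle a vertex. A vertex can be inserted in an edge, or suppressed, by adding a parallel copy of the edge and deleting the original. So we may assume that each move attaches or removes $O(1)$ edges at existing vertices, inside one region.

*Triangles.* Give all oriented edges independent random priorities. Give each corner of a region the priority of the edge leaving it. On a boundary curve of a region, each corner $v$ other than the highest spans a triangle with the nearest higher corners on its two sides. These triangles fill a collar of the boundary curve, whose inner boundary is one loop at the highest corner.

A move cuts and splices boundary curves at $O(1)$ corners. The triangle of a corner $j$ steps from a cut is affected by that cut only if the corner outranks the $j-1$ corners in between. This has probability at most $1/j$. So a move changes $O(\log g)$ triangles on average. Fix priorities for which the total number of changes is $O(e(S)\log g)$.

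For each graph $G$ we obtain a fundamental cycle of $S$,
$$z(G)=\sum(\text{triangles})+\sum_Y y_Y,$$
where $y_Y$ is a singular chain in the region $Y$ bounded by its loops.

*Volume.* The signed volume of a geodesic tetrahedron is a bounded alternating cocycle on $\mathbb H^3\cup\partial\mathbb H^3$. Applied to the vertices of lifts, it defines $\operatorname{vol}(c)$ for singular 3-chains $c$ in $M$.

Choose equivariantly one endpoint of each axis of $\pi_1(M)$. Suppose a connected space $Y$ maps to $M$ with cyclic image. Fix a lift, and a point $\xi_Y$ fixed by the image. We take the chosen endpoint if the image is nontrivial, and any point otherwise. For a 2-chain $y$ in $Y$, let $\nu_Y(y)$ be the volume of the cone from $\xi_Y$ on its lift. The cocycle identity gives $\operatorname{vol}(c)=\nu_Y(\partial c)$ for 3-chains $c$ in $Y$.

Choose a chain $c_G$ in $V$ with boundary $z(G)$, and put
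$$\Phi(G)=\operatorname{vol}(c_G)-\sum_Y\nu_Y(y_Y).$$
This does not depend on the choice of $c_G$ or of the $y_Y$.

Suppose $G^+$ is obtained by adding edges in a region $Y$ of $G$, producing regions $Y_i$. Then $z(G^+)-z(G)$ bounds in $Y$. Also $\nu_Y$ and $\nu_{Y_i}$ agree on $y_{Y_i}$. If $Y_i$ has nontrivial image, this is because the cone points agree. If it has trivial image, its loops lift to loops, and the volume is independent of the cone point. Hence $\Phi(G^+)-\Phi(G)$ is the value of $\nu_Y$ on the changed triangles.

If $G$ is a system for $V$, cap each curve by a singular triangle with three equal vertices. The caps contribute no volume and the pieces of $V$ have cyclic groups, so $\Phi(G)=0$. If $G$ is a system for $W$, the same computation in $W$ gives $\Phi(G)=\operatorname{vol}(M)$. Summing over the moves proves the theorem. ∎

## 3. Normal surfaces

In sections 3–6 we assume $d(S)\ge3$, so $M$ is hyperbolic. By a theorem of Jørgensen and Thurston [KR1, Theorem 1.1], a neighborhood of the thick part of $M$ has a triangulation with $O(\operatorname{vol}M)$ tetrahedra. We may take it to be simplicial. Let $P$ be its 2-skeleton, $\Gamma$ its 1-skeleton, and $t=O(\operatorname{vol}M)$ its number of triangles, or *faces*.

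The components of $M-P$, called *cells*, are open tetrahedra and $\pi_1$-injective open solid tori. So $M-\Gamma$ is an open handlebody, and is irreducible.

Surfaces are closed, co-oriented and transverse to $P$. The *weight* of $F$ is $|F\cap\Gamma|$, and its *pieces* are the components of $F-P$. It meets the faces in circles, *normal* arcs, and *returning* arcs, which have both ends on one edge. The normal arcs cut a face into corner triangles, strips, and one *central region* meeting all three sides.

Call $F$ *clean* if it has no circles and its pieces are incompressible in the cells. The pieces are then disks and annuli which are $\pi_1$-injective in $M$. Call $F$ *tight* if it is clean and has no returning arcs.

We work in a submanifold $R$ of one of three kinds:

- $M$ itself;
- a handlebody of genus at least two with tight boundary;
- a product between two tight surfaces in such a handlebody, parallel to its boundary.

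Let $\mathcal F(R)$ consist of the surfaces in $R$ isotopic in $R$ to $S$, or to a boundary component, respectively. The *inner* side is that of $V$, or of the smaller handlebody. The *height* $h(F)$ is the number of faces whose central region is on the inner side, ignoring half-disks cut off by returning arcs. It is monotone for nested surfaces. Since $\partial R$ is tight, all the disks and bundles used below can be taken in $R$.

Let $D$ be a disk meeting $F$ in $\partial D$. Call $D$ *essential* if $\partial D$ is essential in $F$. Otherwise $D$ and a disk of $F$ bound a ball. The *ball move* along $D$ is the isotopy across this ball.

To *clean* $F$, make ball moves along innermost circles in faces and along compressing disks of pieces. Stop on reaching a clean surface or meeting an essential disk. Each move removes components of $F\cap P$ which lie in a disk of $F$.

Call $F$ *good* if every loop in a piece which is null-homotopic in $M$ is null-homotopic in $F$. Cleaning ends with a clean surface exactly when $F$ is good. The components of $F\cap P$ that remain are then those not lying in disks.

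Two surfaces are *adjacent* if they differ by one center or saddle tangency with the interior of a face. A saddle is an isotopy across a disk in a cell, bounded by an arc $\omega\subset F$ and an arc $\delta$ in the face. We say that it is made toward the side containing $\delta$.

**3.1 Lemma.** *(i) If $F\in\mathcal F(R)$ is not good, the side of the essential disk met in cleaning depends only on $F$. It is the same for adjacent surfaces which are not good.*

*(ii) Suppose $F$ is good and an adjacent surface $F'$ is not. Then the same saddle can be made on the cleaning of $F$. The result is not good, and its intersection with $P$ is $F'\cap P$ less some components lying in disks.*

*Proof.* (i) In a product there are no essential disks, and in a handlebody they are inner. So let $R=M$, and let $\sigma$ be the face of the tangency. The two cells at $\sigma$, joined along $\sigma$, have cyclic fundamental group. Since $\pi_1(F)$ maps onto the non-cyclic group $\pi_1(M)$, the graph $F\cap(P-\operatorname{int}\sigma)$ contains an essential curve. This curve is common to both surfaces and misses the meridians found by cleaning. As $d(S)\ge3$, those meridians belong to the same side.

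(ii) The tangency is a saddle. If $\delta$ ended on a component of $F\cap P$ lying in a disk, each piece of $F'$ could be homotoped into a piece of $F$, and $F'$ would be good. So $\delta$ ends on arcs which survive cleaning.

Push $\omega$ off the discarded disks. Then $\delta\cup\omega$ is a simple closed curve, null-homotopic in $M$, on the boundary of a component of $R$ cut along $P$ and the cleaned surface. That component is $\pi_1$-injective in $M$. So the curve bounds a disk in it, and this disk defines the saddle. ∎

We next describe how to remove returning arcs. Let $F$ be clean, with one side called *forward*, and suppose:

(†) Every returning arc cuts off a *bigon*, that is, a half-disk on the forward side containing no other arc.

A *segment* is a forward interval of an edge between consecutive points of $F$. Given a bigon $\Delta$, let $B$ be the maximal connected union of segments and forward strips containing the segment of $\Delta$. It is an $I$-bundle over a connected graph $\beta$. Let $\ell$ be the number of incidences of segments of $B$ with regions of faces other than strips.

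Take a spanning tree $\tau\subset\beta$, to be specified in 4.1. Push $F$ across a neighborhood of $\Delta\cup(\tau\times I)$. This is a succession of pushes across bigons, and it changes $F$ only in a disk $E$. Removing a segment turns a central region into a strip or corner triangle, a strip into a bigon, and a bigon into a forward disk bounded by a circle. So (†) persists.

The push is followed by *forward cleaning*. The forward side, cut along $P$, consists of $\pi_1$-injective balls and solid tori, and the push does not change this. Compress along all the circles. Each piece lies in the boundary of one of the balls or solid tori. So a piece with boundary, other than a disk or a $\pi_1$-injective annulus, has a boundary curve along which it compresses forward. Compress along such curves as long as possible, discarding spheres and tori as they appear. What remains is clean. Forward cleaning applies in the same way after a forward saddle on a clean surface.

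The push together with forward cleaning is a *collapse*. A *descent* is a sequence of collapses, continued until all components are tight.

Suppose a descent starts with at most two bigons, and let $u$ be the decrease in the number of forward central regions. Each incidence counted by some $\ell$ belongs to an original bigon, or to an original central region which then ceases to be central. Each is counted once. Therefore
$$\sum\ell\le3u+2. \tag{3.2}$$

Call $R$ *minimal* in the following cases:

- $R=M$, and $\mathcal F(R)$ contains no tight surface.
- $R$ is a handlebody, and all tight members of $\mathcal F(R)$ have the height of $\partial R$.
- $R$ is a product, its two ends have different heights, and every tight member of $\mathcal F(R)$ has one of these heights.

In a minimal $R$, suppose we clean a surface and then descend. The *outcome* is the side, inner or outer, of the first essential disk met. If none is met, the outcome is inner or outer according to the component of $\partial R$ which has the height of the final surface.

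A surface without returning arcs has a unique outcome, by 3.1 and the description of cleaning. A surface adjacent to it has at most two returning arcs. They cut off bigons on the side toward which the saddle was made.

**3.3 Theorem.** *If $R$ is minimal, there are adjacent surfaces $F,F'\in\mathcal F(R)$ such that $F$ has no returning arcs and some outcome of $F'$ differs from that of $F$.*

*Proof.* Suppose not. A *disk for $F$* will mean a compressing disk for $F-\Gamma$ in $R-\Gamma$. If such a disk $D$ is not essential, the ball move gives a surface $F_D$ of smaller weight. A *bridge disk* is a disk bounded by an arc of $F$ and an interval of an edge, and otherwise missing $F\cup\Gamma$. Pushing across it is the ball move along the frontier of its neighborhood.

By induction on weight, we give every $F\in\mathcal F(R)$ a label $\lambda(F)$, inner or outer, such that:

1. $\lambda$ is invariant under isotopies transverse to $\Gamma$.
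2. $\lambda(F)=\lambda_D$ for every disk $D$ for $F$. Here $\lambda_D$ is the side of $D$ if $D$ is essential, and $\lambda(F_D)$ otherwise.
3. If $F$ has no returning arcs, $\lambda(F)$ is its outcome.

Assume this below the weight of $F$, so that all $\lambda_D$ are defined. We claim that $\lambda_D=\lambda_{D'}$ in three cases.

*(a) The boundaries are disjoint.* We may make the disks disjoint. Two essential disks lie on the same side, since $d(S)\ge2$. An essential disk survives a ball move along a disjoint disk. If neither is essential, their boundaries bound disjoint or nested disks in $F$. Then the two moves commute, or the outer one subsumes the inner. In each case induction applies.

*(b) The disks are on the same side.* Outermost arc surgery joins them by a chain of successively disjoint disks, and (a) applies.

*(c) They come from bridge disks on opposite sides which meet in one endpoint.* Then $F_D$ and $F_{D'}$ are isotopic transversely to $\Gamma$.

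If $F$ has no returning arcs, define $\lambda(F)$ by (3). Otherwise some arc of $F\cap P$ bounds a bridge disk, or some circle of $F\cap P$ bounds a disk for $F$. To find one, take an outermost returning arc or an innermost circle essential in $F-\Gamma$, and remove trivial circles by exchanging disks. Call these curves *visible*.

Two visible curves have disjoint interiors. Visible arcs on opposite sides share at most one endpoint. So by (a)–(c) all visible curves give the same value $\lambda_D$, and we take this as $\lambda(F)$.

To prove (1), it suffices to compare adjacent surfaces. If neither has returning arcs, use our supposition. If both do, their visible curves can be drawn on one surface with disjoint interiors, and (a)–(c) apply.

Suppose only $F'$ has returning arcs. The first step in its cleaning and descent which is not an isotopy transverse to $\Gamma$ uses a disk $D$. Either $D$ comes from a visible curve or $\partial D$ misses all visible curves. So $\lambda_D=\lambda(F')$. By induction the later steps preserve labels, so $\lambda(F')$ is an outcome of $F'$. By our supposition it equals $\lambda(F)$.

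For (2), use (1) to isotope $D$ into a face. Then $\partial D$ is visible, or the cleaning of $F$ can begin with $D$. This completes the induction.

Now take disjoint surfaces $F_0,F_1\in\mathcal F(R)$ near the inner and outer ends of $R$. Each is a copy of a component of $\partial R$, or bounds a thin neighborhood of a spine missing $\Gamma$. By (2) and (3) their labels differ.

Tube $F_0$ to small spheres about the vertices between $F_0$ and $F_1$. By (2) its label is unchanged. A generic product isotopy to $F_1$ is now transverse to $\Gamma$ except at tangencies with edges. Each of these is a push across a bridge disk or its inverse. So the labels agree, a contradiction. ∎

## 4. Canonical graphs

The weight of a normal surface may be enormous. We extract from it a small graph which changes little under a collapse.

Let $A=A(F)$ be the ribbon graph formed by the arcs of $F\cap P$. Order the normal arcs by face, then by the corner they cut off, then by distance from that corner. Put the returning arcs last. The two arcs of a strip are consecutive, so strips inherit an order.

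Form the dual graph, with a vertex for each boundary curve of the ribbon graph and an edge for each arc. Identify to a single *root* all boundary curves which are not null-homotopic in $M$. Let $T$ be the *greedy forest*: an arc belongs to $T$ if its dual edge closes no cycle with earlier edges.

Define $c(F)$ by pruning $A-T$ and discarding circle components. If $F$ is clean, the regions of $c(F)$ are disks and annuli. Components of $A$ lying in disks contribute nothing to $c(F)$. So cleaning a good surface does not change $c(F)$.

**4.1 Lemma.** *Let $F$ be clean and connected. Let $F''$ result from a collapse, or from a forward saddle and forward cleaning, in which case put $\ell=1$. Let $\mathcal M$ be the set of curves used in the essential compressions. Then $c(F)$ can be changed to $c(F'')\cup\mathcal M$ in $O(\ell+|\mathcal M|)$ moves, through graphs whose regions have cyclic image in the forward side.*

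*If $F$ and $F'$ are adjacent and good, then $c(F)$ can be changed to $c(F')$ in $O(1)$ moves, through graphs with cyclic regions.*

*Proof.* We treat a collapse. Let $F'$ be the surface after the push, with graph $A'$ and forest $T'$.

*Step 1: the size of $B$.* Thicken $B$ to an $I$-bundle over a surface $Y\simeq\beta$. Call a boundary circle of $Y$ *plain* if it is null-homotopic in $M$ and has none of the $\ell$ incidences. Let $a$ be the number of plain circles.

In the graph dual to $\beta$, identify the other circles to a root, and let $D$ be the greedy spanning tree. It has $a$ edges. The graph $\beta-D$ is a spine of the surface $Y^+$ obtained by capping the plain circles. Choose $\tau\subset\beta-D$, and put $k=b_1(Y^+)=1-\chi(\beta)-a$.

Replace the horizontal boundary of the bundle by its vertical annuli. This changes $\chi(F)$ by $-2\chi(\beta)$. Every component of the new surface contains a vertical annulus, so at most $a+\ell$ components are spheres. The other components therefore have total Euler characteristic at least $\chi(F)+2(k-1)-2\ell$.

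Further compressions lead to $F''$ and do not lower this total. Since $\chi(F'')=\chi(F)+2|\mathcal M|$, we get
$$k\le\ell+|\mathcal M|+1 .$$

*Step 2: all but $k$ strips of $D$ have both arcs in $T$.* Add the strips to the dual graph in order. A strip $s\in D$ joins two different components, at least one of which is not the root component. Over such a component, the earlier arcs of $A$ form a double cover. If this cover is trivial, the two arcs of $s$ attach its two sheets, and both belong to $T$.

So $s$ can be an exception only if each of its two components is rooted or *twisted*, meaning that its cover is connected. Each exception lowers the number of rooted or twisted components by one. That number rises only when a strip closes a twisted cycle in a component which was neither rooted nor twisted.

These cycles are disjoint, and they give disjoint one-sided curves in $Y^+$. Such curves are independent in $H_1(Y^+;\mathbb Z/2)$. So there are at most $k$ of them, and at most $k$ exceptions.

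It follows that at most $2k$ strips of $\beta-\tau$ have an arc in $A-T$.

*Step 3: the forests nearly agree.* Let $A_0$ be the set of arcs of $A$ which do not meet $B$. They are also arcs of $A'$. Apart from these and the arcs of the strips of $B$, each of $A$ and $A'$ has at most $2\ell$ arcs. So only $O(\ell)$ boundary curves of $A$ or $A'$ run both along $A_0$ and outside it.

Identify these curves to the root, and let $T_0$ be the greedy forest on $A_0$ in the resulting graph, which is the same for $A$ and $A'$. An edge closing a cycle of earlier edges before the identification still does so afterwards. Hence $T_0\subset T$ and $T_0\subset T'$. Each of the forests $T\cap A_0$ and $T'\cap A_0$ has at most $O(\ell)$ further edges, since only $O(\ell)$ vertices were identified.

*Step 4: the moves.* Put $n=\ell+|\mathcal M|$. By Steps 1–3, the graphs $A-T$ and $A'-T'$ differ outside the disk $E$ in $O(n)$ edges. Each meets $E$ in a forest and meets $\partial E$ in $O(n)$ points.

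Adding an edge to a graph adds at most three edges to the graph obtained by pruning and discarding circles. So the same statements hold for $c(F)$ and $c(F')$.

The curves of $\mathcal M$ are circles of $F'\cap P$ or boundary curves of $A'$. They cross nothing outside $E$, and they meet $\partial E$ in $O(n)$ points. The graph $c(F')$ is $c(F'')$ together with at most three edges on each of at most $|\mathcal M|+1$ discarded tori.

Starting from $c(F)$, add $\partial E$ and delete what lies inside $E$. Then add the missing edges of $c(F'')\cup\mathcal M$, and delete everything else. This takes $O(n)$ moves. Each intermediate graph contains one of
$$c(F),\qquad (c(F)-E)\cup\partial E,\qquad c(F'')\cup\mathcal M .$$
The regions of the first two are cyclic. Those of the third come from disks, annuli, and boundaries of balls and solid tori on the forward side. So all regions have cyclic image there.

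A tangency changes $O(1)$ arcs in a disk. In that case Steps 3 and 4 alone prove the remaining assertions. ∎

**4.2 Lemma.** *If two tight surfaces of the same height bound a product $Z$, their canonical graphs are isotopic in $Z$.*

*Proof.* No central region lies in $Z$. So each component of $Z\cap P$ is a cone on a vertex or an $I$-bundle over a graph. A cone meets $\partial Z$ in a graph lying in a disk.

Consider a bundle with both ends on the same surface. It is trivial, since a Möbius band with boundary in that surface would have to separate $Z$. Its two ends are disjoint and homotopic, so they are cyclic. Thus cones and these bundles contribute nothing to the canonical graphs.

The remaining bundles identify the other components of the two ribbon graphs. The identification preserves the order and the root, so it matches the canonical graphs. Their neighborhoods are homotopic incompressible subsurfaces, or are both complements of a disk. In either case they are isotopic. ∎

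## 5. The lower bound

Let $R$ be a handlebody with tight boundary. Let $e(R)$ be the least number of moves from $c(\partial R)$ to a system for $R$, through graphs whose regions have cyclic image in $\pi_1(R)$.

Suppose that compression along $\mathcal M$ leaves handlebodies $R_j$, besides balls and solid tori. Any sequence of moves on $\partial R_j$ can be made on $\partial R$ in the presence of $\mathcal M$. Indeed, by general position its graphs miss the disks left by the compressions. Systems for the $R_j$, together with $\mathcal M$, form a system for $R$.

**5.1 Theorem.** $e(R)=O\big(h(\partial R)+g(R)-1\big)$.

*Proof.* We induct on genus, and then on height.

Suppose $R$ is not minimal. Choose a tight $F_1\in\mathcal F(R)$ with $h(F_1)<h(\partial R)$, of the largest such height. The product between $F_1$ and $\partial R$ is minimal, and all surfaces in its family are good.

Theorem 3.3 gives adjacent surfaces there which lead to tight surfaces of the two heights. By 4.1, 4.2 and (3.2), we can change $c(\partial R)$ to $c(F_1)$ in $O(h(\partial R)-h(F_1))$ moves. Now apply induction to the handlebody bounded by $F_1$.

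Suppose $R$ is minimal, and take $F,F'$ from 3.3. A surface which is not good has inner outcome, so at least one of them is good.

*Both are good.* Then the cleaning of $F$ is tight, of height $h(\partial R)$. So $c(\partial R)$ is $O(1)$ moves from $c(F')$. The descent from the cleaning of $F'$ meets an essential disk, so it goes inward.

*One is not good.* By 3.1(ii), there is a clean surface $F_1$ with an outer outcome, and a saddle on it giving a surface $F_2$ which is not good. Forward cleaning of $F_2$ must meet an essential disk, so the saddle is inward.

If $F_1$ has bigons then $F_2$ has none, so the bigons of $F_1$ point outward. The descent from $F_1$ therefore connects $c(F_1)$ to $c(\partial R)$ in $O(h(\partial R)-h(F_1)+1)$ moves. Any bigons of $F_2$ point inward, and $h(F_2)\le h(F_1)+1$. Clean $F_2$ forward and descend.

In both cases the inward descent ends with tight surfaces bounding disjoint handlebodies $R_j$. It uses a nonempty set $\mathcal M$ of meridians, and
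$$\sum_j\big(g(R_j)-1\big)=g(R)-1-|\mathcal M| .$$
By 4.1 and (3.2),
$$e(R)\le O\Big(h(\partial R)-\sum_j h(\partial R_j)+|\mathcal M|\Big)+\sum_je(R_j),$$
the bounded terms being absorbed by $|\mathcal M|\ge1$. Induction completes the proof. ∎

**5.2 Corollary.** *$e(S)=O(t+g)$, and $S$ is isotopic to a clean surface with at most two returning arcs.*

*Proof.* If $S$ is isotopic to a tight surface, apply 5.1 to its two sides.

Otherwise $M$ is minimal. In 3.3 the surface $F$ is then not good, and by 3.1(i) the surface $F'$ is good. Let $F_1$ be the cleaning of $F'$. Its descent compresses to one side. By 3.1(ii), a saddle on $F_1$ followed by forward cleaning compresses to the other side.

On each side, $O(t+g)$ moves take $c(F_1)$ to a union of meridians and of canonical graphs of tight surfaces. These surfaces bound disjoint handlebodies. Apply 5.1 to each. ∎

## 6. The genus

It remains to absorb the term $g$. As in [Sc] and [KR2], we look for a subsurface which lies in an $I$-bundle on both sides of $S$.

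**6.1 Lemma.** *Let $N$ be an $I$-bundle over a connected surface, embedded in a handlebody $H$ and meeting $\partial H$ in its horizontal boundary $Y$. Let $Y_1\subset Y$ and $Y_2\subset\partial H-Y$ be connected non-cyclic subsurfaces. Then some meridian misses $Y_1$ or $Y_2$.*

*Proof.* If a component of $Y$, with its complementary disks added, is compressible, then $Y$ contains a meridian. This meridian misses $Y_2$.

Otherwise every component of $Y$ has non-cyclic image in $\pi_1(H)$. Each vertical annulus is then incompressible or has both boundary curves inessential. Let $\mathcal A$ consist of the incompressible ones which are not boundary parallel.

Some meridian $m$ misses $\mathcal A$: if $\mathcal A$ is nonempty, boundary compress an outermost annulus. Either $m$ misses $Y$, or it lies in the union of $Y$ with complementary disks and annuli. In the second case it misses $Y_2$. ∎

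**6.2 Theorem.** $g=O(t)$.

*Proof.* Take the clean surface of 5.2, with graph $A$, so that $r(A)=2g-2$. Call an arc *regular* if it has strips on both sides. The number $b$ of other arcs is at most $6t+6$.

Thicken the strips on each side to an $I$-bundle. This gives involutions $\iota_V$ and $\iota_W$, defined near the regular arcs. Each takes a regular arc to a neighbor in the order of section 4.

Let $A_j$ be the union of the first $j$ arcs, and $A_j^\circ$ the union of the regular ones among them. Suppose $2g-2\ge7b+6$. By 1.1 there are $j_1<j_2<j_3$ with $r(A^\circ_{j_i})=i(2b+2)$. Let $N_1,N_2,N_3$ denote neighborhoods of increasing widths, compatible with the involutions. Consider
$$N_1(A^\circ_{j_1}),\qquad N_2(A^\circ_{j_2})-N_1(A_{j_1+1}),\qquad N_3(A^\circ_{j_3})-N_2(A_{j_2+1}).$$

Each of these has $r\ge1$ by 1.1, since the non-regular arcs make at most $2b$ cuts. Choose a non-cyclic component $Y_i$ of the $i$th. The set $Y_i\cup\iota_VY_i\cup\iota_WY_i$ lies in $N_i(A_{j_i+1})$. It follows that $Y_k$ misses this set whenever $k\ne i$.

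By 6.1, at most one $Y_i$ meets every meridian of $V$, and at most one meets every meridian of $W$. So some $Y_i$ misses a meridian of each. This gives $d(S)\le2$, a contradiction. Hence $2g-2<7b+6$. ∎

Since $t=O(\operatorname{vol}M)$, the Main Theorem follows from 2.1, 5.2 and 6.2.

## 7. Examples

**7.1 Example.** *The lower bound is attained in every genus.*

Let $V$ be the orientable $I$-bundle over a disk with $g$ twisted bands. Let $a$ be the core of its vertical boundary, and let $X$ be the union of the $g$ meridians lying over the cocores. Every meridian meets $a$, and $a\cup X$ fills $S$ with $2g$ crossings.

Write $T_a$ and $T_X$ for the Dehn twists. By [FM, Proposition 3.4], $a$ and $T_X(a)$ fill. Put $f=T_a^NT_X$ and $x_i=f^i(a)$. Let the meridians of $W$ be the images of those of $V$ under $f^3T_a^N$.

Write $d_i$ for projection distance in the annulus about $x_i$. The meridians of $V$ have bounded projection to the annulus about $a$ [MS, Theorem 10.1]. So as $N\to\infty$, the quantities $d_i(x_{i-1},x_{i+1})$, $d_0(m,x_1)$ and $d_3(x_2,m')$ tend to infinity. This holds uniformly over meridians $m$ of $V$ and $m'$ of $W$.

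Say that a curve $z$ is *past $i$* if it meets $x_i$ and $d_i(x_{i-1},z)>L$. By Behrstock's inequality [Be], we can choose $L\ge4$ so that this implies $d_{i-1}(x_i,z)\le L$.

Let $z$ be past $i\ge2$, and let $z'$ miss $z$. Then $z'$ meets $x_{i-1}$. Otherwise it would meet $x_i$, giving $d_i(x_{i-1},z)\le4$. Hence $z'$ is past $i-1$ when $N$ is large. Meridians of $W$ are past $3$, and no meridian of $V$ is past $1$. So $d(S)\ge3$.

The manifold is obtained from the double of $V$ by surgery on seven level copies of $a$ or $X$. The exterior of this link can be triangulated with $O(g)$ tetrahedra, so $\operatorname{vol}(M)=O(g)$ by [Th, Chapter 6]. By 1.2, $e(S)\ge(g-1)/2$.

**7.2 Example.** *The logarithm is necessary.*

For large even $m$, let $S$ be a double cover of $\mathbb R^2/(m\mathbb Z)^2$ branched at the $m^2$ integer points. Its genus is $g=1+m^2/2$. There are four such covers, so the twelfth power of $L=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ lifts. Let $k$ be the largest multiple of $12$ with $\|L^k\|\le m$, so that $k$ is comparable to $\log g$. Let $\phi$ be a lift of $L^k$.

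The mapping torus of $\phi$ covers a fixed hyperbolic orbifold with degree $2m^2k$. Its volume is therefore comparable to $g\log g$.

Let $G\subset S$ be the lift of the unit grid. We claim that $G$ and $\phi(G)$ are $O(g)$ moves apart. We work in the torus, through graphs whose regions are disks with at most one branch point. Each such move lifts to two moves between admissible graphs.

Let $Q$ be a generic pair of circles cutting the torus into a square. For a direction $u$, the *$u$-comb* is $Q$ together with a tooth from each branch point. The tooth runs in direction $u$ to the next branch point or to $Q$.

Both grids have edges of length at most $m$, so each meets $Q$ in $O(m^2)$ points. Adding $Q$ and deleting edges takes one grid to the horizontal comb, and the other to a $u$-comb, in $O(m^2)$ moves.

Now treat the lines parallel to $u$ from right to left, starting on each line at its free tip. Replace each tooth by a horizontal tooth pointing right. The new tooth crosses no remaining old tooth. This takes $2m^2$ moves and proves the claim.

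The closure of the set of meridians is nowhere dense in projective lamination space [Ma]. So we may choose $V$ such that neither lamination of $\phi$ lies in this closure. Let $M_n$ be obtained by gluing two copies of $V$ by $\phi^n$. The distances of these splittings tend to infinity [AS, Theorem 1.1]. Their edge distances are at most $O(ng)$ plus a constant independent of $n$.

For large $n$, Namazi and Souto [NS] construct a metric on $M_n$ with curvature close to $-1$. It contains a nearly isometric copy of $n-o(n)$ fundamental domains of the infinite cyclic cover of the mapping torus. By straightening [Th, Chapter 6], the hyperbolic volume of $M_n$ is at least a universal multiple of the volume of that metric. Hence $e(S)\log g=O(\operatorname{vol}M_n)$ for large $n$.

**7.3 Comment.** *The hypothesis $d(S)\ge3$ cannot be weakened.*

A system contains at least $g-1$ nonparallel curves. In an irreducible splitting each of them must lose an edge on the way to a system for the other side. So $e(S)\ge g-1$.

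Casson and Gordon found a hyperbolic manifold with strongly irreducible splittings of arbitrarily large genus (see [KR2]). For these $e(S)$ is unbounded while the volume is fixed. By 6.2 they have distance exactly two once the genus is large.
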